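\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
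\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ol}{\overline}

\title{Existence and number of $K$-forms\\ under finite automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given an object over a number field $K$ with finitely many automorphisms, its $K$-forms are the torsors under a finite group scheme, which in general is not constant. We prove that every non-trivial finite group scheme over $K$ has infinitely many torsors, so that the number of forms is always one or infinite. The main step is a Hasse principle for all non-abelian finite simple groups: an embedding problem whose kernel has no abelian composition factor has a weak solution as soon as it has one at the real places, and its behaviour there can be prescribed. As an application, we answer a question of Der\'e and Witdouck for all characteristically nilpotent Lie algebras.
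\end{abstract}

\section{Introduction}

Given a number field $K$ and an object over $\ol K$, such as a Lie algebra or a projective variety, a $K$-form of it is an object over $K$ that becomes isomorphic to it over $\ol K$. Two questions precede any classification: whether a form exists, and how many there are. In this paper we answer the second question for all objects with a finite automorphism group, and the first whenever that group has no abelian composition factor.

Our first motivation comes from nilpotent groups. The rational forms of a real nilpotent Lie algebra correspond to the commensurability classes of lattices in its Lie group, and their study is part of the classification programme of Grunewald and Segal \cite{GS}. Der\'e and Witdouck \cite[Theorem 5.5]{DW} found that a Lie algebra associated to a graph has either one or infinitely many rational forms, and asked whether this is a general phenomenon \cite[Question 5.7]{DW}. Some hypothesis is needed, since the complex simple Lie algebra of type $G_2$ has exactly two rational forms. For graphs the dichotomy is governed by the component group of the automorphism group. This finite group has trivial Galois action, so its cyclic subgroups are defined over $\Q$, and cyclic field extensions supply infinitely many forms. For other Lie algebras the component group is a non-constant group scheme and the argument breaks down. For instance, if the Galois group acts on a non-abelian simple group $S$ through all of $\Aut(S)$, then no proper non-trivial subgroup is defined over $K$, and it is not clear that there is even one non-trivial torsor.

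The same questions arise in arithmetic geometry. The inverse Galois problem for finite group schemes asks for a connected torsor, and a conjecture of Darda and Yasuda predicts the growth of the number of torsors, see \cite{DY}. A conjecture of Colliot-Th\'el\`ene predicts that the Brauer--Manin obstruction controls the rational points on homogeneous spaces of $\SL_n$ with finite stabilizers, or equivalently the solutions of finite embedding problems \cite{PS}.

The known results concern special classes of groups. Colliot-Th\'el\`ene's conjecture holds for iterated semi-direct products of abelian groups \cite{Har}, for supersolvable stabilizers \cite{HW}, for solvable ones by recent work of Demeio \cite{Dem}, and for certain non-solvable families \cite{BN}. Real approximation holds for group schemes split by a $2$-primary extension \cite{HLL}. An embedding problem with simple kernel $S$ is trivially solvable if $\Aut(S)$ splits over $S$, but this fails for infinitely many $S$ \cite{LMM}. The closest earlier result we know is due to Ishkhanov and Lur'e \cite{IL}, who showed that for the kernel $\PSL_2(p^2)$ the only obstructions are at the real places. The theorems below hold without any restriction on the simple groups involved.

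\begin{theorem}[Number of forms]\label{thm:number}
Let $F\neq 1$ be a finite group scheme over a number field $K$. Then infinitely many classes in $H^1(K,F)$ are trivial at every real place. Moreover, one of these classes twists $F$ into a group scheme that has a non-trivial abelian $K$-subgroup.
\end{theorem}

\noindent In particular, a curve of genus at least $2$ over $K$, or any projective variety with finite automorphism group, has infinitely many twists as soon as it has a non-trivial automorphism over $\ol K$.

Write $\Gamma=\Gal(\ol K/K)$, and let $\Gamma_v\subset\Gamma$ be a decomposition group at the place $v$. All sections of profinite groups are continuous homomorphisms.

\begin{theorem}[Existence of forms]\label{thm:existence}
Let $1\to F\to\E\to\Gamma\to1$ be an exact sequence of profinite groups, where $F$ is finite and has no abelian composition factor. Suppose that a section $s_v:\Gamma_v\to\E$ is given for every real place $v$. Then there is a section $s:\Gamma\to\E$ whose restriction to each of these $\Gamma_v$ is $F$-conjugate to $s_v$.
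\end{theorem}

\noindent Equivalently, if $X$ is a homogeneous space of $\SL_n$ over $K$ with such a geometric stabilizer, then $X$ has a rational point as soon as it has points at the real places, and $X(K)$ is dense in $\prod_{v\text{ real}}X(K_v)$. Finite places impose no condition. So a curve of genus at least $2$ with such an automorphism group is defined over its field of moduli if and only if it is defined over the real completions of that field. The solutions we construct are not proper in general, so they do not realize $F$ as a Galois group.

A Lie algebra is \emph{characteristically nilpotent} if all its derivations are nilpotent, that is, if the identity component of its automorphism group is unipotent.

\begin{theorem}[Rational forms]\label{thm:lie}
Let $\g$ be a rational Lie algebra with algebraic automorphism group $G$, and let $\n$ be a real characteristically nilpotent Lie algebra.
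\begin{enumerate}[label=(\roman*)]
\item If $G$ has a non-trivial finite $\Q$-subgroup meeting $G^0$ trivially, then $\g\otimes\R$ and $\g\otimes\C$ have infinitely many rational forms.
\item If $\g$ is characteristically nilpotent, then $\g\otimes\R$ and $\g\otimes\C$ have exactly one rational form when $G$ is connected, and infinitely many otherwise.
\item Suppose that the component group of $\Aut(\n\otimes\C)$ has no abelian composition factor. Then $\n$ has a rational form if and only if $\n\otimes\C$ is isomorphic to all its conjugates under $\Aut(\C)$.
\end{enumerate}
\end{theorem}

The proofs use the classification of finite simple groups. For the difficult groups of Lie type we solve the problem inside the normalizer of a torus, with a generic Weyl group component. This is modelled on the use of maximal tori in the Galois cohomology of semisimple groups, compare \cite{Bor}. Here, however, the torus is finite and the Galois action on it is not cyclotomic, so the local problem needs a separate solution.

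Section \ref{sec:groups} collects what we need about simple groups. Section \ref{sec:cohomology} recalls the tools from Galois cohomology and treats solvable kernels. Section \ref{sec:tori} is the core of the paper and deals with normalizers of tori. Theorems \ref{thm:number} and \ref{thm:existence} are proved in Section \ref{sec:finite}, and Theorem \ref{thm:lie} in Section \ref{sec:applications}.

\section{Finite simple groups and their automorphisms}\label{sec:groups}

Let $S$ be a non-abelian finite simple group. We do not count the Tits group among the groups of Lie type. If $S$ is of Lie type in characteristic $p$, then $\Aut(S)=\ol G\rtimes\Psi$, where $\ol G$ is the group of inner-diagonal automorphisms and $\Psi$ is generated by field and graph automorphisms \cite[Theorem 2.5.12]{GLS}. We put $D=\ol G/S$. The following consequence of Lang's theorem is \cite[Proposition 4.9.1]{GLS}.
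\begin{equation}\label{eq:lang}
\text{If $\psi\in\Psi$ is a field or graph-field involution, all involutions in $\ol G\psi$ are $\ol G$-conjugate.}
\end{equation}
As usual, $q=p^m$, and $\epsilon=\pm1$ distinguishes untwisted from twisted groups.

\begin{definition}
We call $S$ \emph{toral} in the following cases.
\begin{enumerate}[label=(T\arabic*)]
\item $S=A_{n-1}^\epsilon(q)$ with $n\geq3$, or $S=E_6^\epsilon(q)$, and $D\neq1$.
\item $S=D_n^\epsilon(q)$ with $n\geq5$ odd and $q\equiv\epsilon\bmod4$.
\item $S=D_n^+(q)$ with $n\geq4$ even and $q$ odd. Here we define $\epsilon$ by $q\equiv\epsilon\bmod 4$.
\end{enumerate}
\end{definition}

\subsection{Normalizers of tori}

Let $S$ be toral. Let $\bG$ be the pinned simply connected group of its type over $\ol\F_p$, with maximal torus $\bT$, Weyl group $W$, coroot lattice $Q^\vee$ and weight lattice $\Lambda$. Let $\phi$ be the $p$-Frobenius, $\iota$ the Chevalley involution, which inverts $\bT$, and $\Delta$ the group of pinned graph automorphisms. Both $\phi$ and $\iota$ commute with each other and with $\Delta$. Put $\Phi=\phi^m$ if $\epsilon=1$ and $\Phi=\iota\phi^m$ if $\epsilon=-1$. Then $S=\bG^\Phi/Z$, where $Z=Z(\bG)^\Phi$, and $\ol G$ is the group of $\Phi$-fixed points of the adjoint group.

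In cases (T1) and (T2) we take for $\Psi$ the group of automorphisms generated by $\phi$ and $\iota$. In case (T3) the involution $\iota$ is inner. There we take $\Psi=\langle\phi\rangle\times\Delta$ if $\epsilon=1$, and $\Psi=\langle\iota\phi\rangle\times\Delta$ if $\epsilon=-1$, in which case $m$ is odd.

The map $\Phi$ raises $\bT$ to the power $\epsilon q$. Let $M\subset\ol\F_p^\times$ be the cyclic group of order $q-\epsilon$, and put
\[
T=\bT^\Phi=Q^\vee\otimes M,\qquad N=N_\bG(\bT)^\Phi .
\]
Then $N/T=W$ and $T\neq Z$. We write $\ol T\subset\ol N\subset\ol G$ for the corresponding subgroups of the adjoint group, so that $\ol G=S\ol T$.

For a root $\alpha$, let $C_\alpha\subset N$ be the set of lifts of the reflection $s_\alpha$ that lie in the root subgroup $\SL_2$ of $\alpha$. It is a coset of $\alpha^\vee(M)$, and its elements have order dividing $4$. The root system is simply laced of rank at least $2$, so $\alpha$ takes the value $-1$ on some coroot. Hence $\alpha$ is primitive in $\Lambda$, the map $\alpha:T\to M$ is onto, and
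\begin{equation}\label{eq:transitive}
\text{$T$ acts transitively on $C_\alpha$ by conjugation.}
\end{equation}

\begin{lemma}\label{lem:involutions}
If $S$ is toral, every involution of $\Aut(S)$ is $S$-conjugate to an element of $\ol N\rtimes\Psi$.
\end{lemma}

\begin{proof}
Since $\Aut(S)=S\cdot(\ol N\rtimes\Psi)$, we may conjugate by any automorphism. In cases (T2) and (T3), let $d_i$ be the degrees of $W$. As $\epsilon q\equiv1\bmod4$, the product $\prod(q^{d_i}-\epsilon^{d_i})$ has the same $2$-part as $|N|=\prod (q-\epsilon)d_i$. So $\ol N\rtimes\Psi$ has odd index and Sylow's theorem applies. In case (T1), by \eqref{eq:lang} we only need to consider involutions in $\ol G\langle\iota\rangle$.

In type $A_{n-1}$, the group $\ol G$ is $\GL_n^\epsilon(q)/M$ and $\iota$ is the inverse transpose. Suppose $g\in\GL_n^\epsilon(q)$ satisfies $g^2=\lambda\in M$. If $\lambda\in M^2$, we rescale so that $\lambda=1$. Then $g$ has the Jordan form of a diagonal matrix if $p$ is odd, and of a permutation matrix if $p=2$. If $\lambda\notin M^2$, then $\Phi$ exchanges the two eigenvalues, so $g$ has the Jordan form of a sum of blocks $\left(\begin{smallmatrix}0&\lambda\\1&0\end{smallmatrix}\right)$. Centralizers in $\GL_n$ are connected, so $g$ is conjugate in $\GL_n^\epsilon(q)$ to a monomial matrix.

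If $g\iota$ is an involution modulo $M$, then $g^t=\pm g$, and conjugation by $h$ replaces $g$ by $hgh^t$. Over $\ol\F_p$ there are at most two orbits, the alternating and the non-alternating one. The stabilizers are connected, except for the orthogonal group with $p$ odd, which has two components. By Lang's theorem the orbits of $\GL_n^\epsilon(q)$ are represented by the standard alternating matrix and the matrices $\diag(\lambda,1,\dots,1)$ with $\lambda\in M$. These are monomial.

In type $E_6$, let $\gamma\in\Delta$ be non-trivial. For a root $\beta$ put $y_\beta=\beta^\vee(-1)$ if $p$ is odd, and let $y_\beta$ be the lift of $s_\beta$ in the root subgroup $\SL_2(\F_2)$ if $p=2$. The involutions in the adjoint algebraic group extended by $\gamma$ have connected centralizers. Their classes are represented by products of elements $y_\beta$ for pairwise orthogonal roots, by $\gamma$, and by $\gamma y_\beta$ with $\beta$ the highest root. See \cite[\S\S4.3--4.5]{GLS} for $p$ odd, and \cite{AS,LS} for $p=2$, where $y_\beta$ is conjugate in $\SL_2(\F_2)$ to a root element. All these representatives normalize $\bT$ and are fixed by $\Phi$, so Lang's theorem finishes the proof.
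\end{proof}

\subsection{The remaining simple groups}

\begin{lemma}\label{lem:nontoral}
Suppose that $S$ is neither toral nor the Tits group. Then one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item $S$ has a complement in $\Aut(S)$ that normalizes a Sylow $2$-subgroup of $S$.
\item $\Out(S)=\Z/2\times\Psi$, and no involution of $\Aut(S)$ has both components non-trivial. Moreover, there are a cyclic $2$-group $M$ of order at least $4$ with an action of $\Psi$ and a homomorphism
\[
j:(M\rtimes\{\pm1\})\rtimes\Psi\to\Aut(S),
\]
where $-1$ inverts $M$ and commutes with $\Psi$. The map $j$ lifts $(t,\pm1,\psi)\mapsto(t\bmod M^2,\psi)$, and its image normalizes a Sylow $2$-subgroup of $S$.
\end{enumerate}
Unless $S$ is of Lie type in characteristic $2$, the action on the Sylow subgroup is through a $2$-group.
\end{lemma}

\begin{proof}
For sporadic groups, and alternating groups other than $A_6=\PSL_2(9)$, there is a complement of order at most $2$ \cite{ATLAS}, and (a) holds. If $p=2$, then $D=1$ and $\Psi$ normalizes the unipotent radical of a Borel subgroup, so (a) holds again.

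Let $p$ be odd. Then $|D|\leq 2$ and $\Psi$ is abelian. Let $\Psi_0$ be the odd part of $\Psi$. The centralizer $C_S(\Psi_0)$ contains the image of the group of the same type over a subfield $\F_{q_0}$ of odd degree, or contains $G_2(q_0)$ if $S={}^3D_4(q)$. By the order formulas it has odd index in $S$. So if $R\subset\Aut(S)$ is a $2$-group commuting with $\Psi_0$, then $R\Psi_0$ normalizes a Sylow $2$-subgroup of $C_S(\Psi_0)$, which is one of $S$. All groups constructed below have the form $R\Psi_0$, because $\Psi_0$ acts trivially on any cyclic $2$-group. If $D=1$, the complement is $\Psi$. Three cases remain.

\emph{Type $D_n^\epsilon$ with $n$ odd and $q\equiv-\epsilon\bmod 4$.} Present $S$ as in case (T2). As $q-\epsilon\equiv2\bmod4$, the Sylow $2$-subgroup of $\ol T$ is elementary abelian and centralized by $\Psi$. It contains an element $t\notin S$, and $\langle t\rangle\times\Psi$ is a complement.

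\emph{Types $A_1$, $B_n$, $C_n$, $E_7$.} The simple roots whose fundamental weight lies outside the root lattice are pairwise non-adjacent. The diagonal map from $\SL_2$ to the product of their root subgroups is defined over $\F_p$ and sends $-1$ to the non-trivial central element. It induces a map $\PGL_2(q)\rtimes\Psi\to\Aut(S)$ under which the preimage of $S$ is $\PSL_2(q)$. Let $M$ be the $2$-part of $\F_q^\times$, embedded by $t\mapsto\diag(t,1)$. If $q\equiv3\bmod 4$, then $M\times\Psi$ gives a complement. If $q\equiv1\bmod4$, we send $-1$ to $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\in\PSL_2(q)$ and obtain (b). The claim about involutions is \eqref{eq:lang}.

\emph{Type ${}^2D_n$ with $n$ even.} The group $\Aut(S)$ consists of the semilinear similitudes, modulo scalars, of the orthogonal sum of $n-1$ planes $(\F_q^2,xy)$ and the plane $(\F_{q^2},z\bar z)$, see \cite[\S2.8]{KL}. The group $\Psi$ is generated by the $p$-th power map $\phi$ on all coordinates, which has order $2m$. The first component of a similitude in $\Out(S)$ is its multiplier modulo squares. Let $M$ be the $2$-part of $\F_{q^2}^\times$, and define
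\[
j(t):\ (x,y)\mapsto(t\bar t x,y),\ z\mapsto tz,\qquad\qquad j(-1):\ (x,y)\mapsto(y,x),\ z\mapsto\bar z .
\]
The required relations hold modulo scalars. The similitude $j(t)$ is proper, and its multiplier $t\bar t$ is a square exactly when $t\in M^2$. The isometry $j(-1)$ is a product of $n$ reflections, so it lies in $S$.

Finally, an involution with both components non-trivial would be an improper similitude $g$ with non-square multiplier $\mu$ and with $g^2=\lambda$ scalar. Then $\mu=\pm\lambda$. If $\lambda$ is not a square, then $\det g=(-\lambda)^n=\mu^n$, so $g$ is proper. If $\lambda$ is a square, then $\mu=-\lambda$ and both eigenspaces of $g$ are totally isotropic, which is impossible for a form of minus type.
\end{proof}

\section{Galois cohomology}\label{sec:cohomology}

\subsection{Definitions and relation to $K$-forms}

For a field $k$ of characteristic zero, an \emph{extension of $\Gamma_k$ by $F$} is an exact sequence $1\to F\to\E\to\Gamma_k\to1$ of profinite groups with $F$ finite. Sections are called conjugate if they are conjugate under $F$. For a finite group scheme $F$, the conjugacy classes of sections of $F\rtimes\Gamma_k$ form the set $H^1(k,F)$. Over a number field, a \emph{real datum} is a family of sections $s_v$ over the $\Gamma_v$ with $v$ real. A global section \emph{matches} it if its restrictions are conjugate to the $s_v$.

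For a finite Galois module $B$, put $\widehat B=\Hom(B,\ol k^\times)$. We write $\Sha^i(K,B)$ for the group of everywhere locally trivial classes. The following facts are in \cite[Chapters VII--IX]{NSW} and \cite[Chapter I]{Mil}.

\begin{theorem}\label{thm:duality}
Let $B$ be a finite Galois module.
\begin{enumerate}[label=(\roman*)]
\item Over a non-archimedean local field $k$, the group $H^2(k,B)$ is dual to $\widehat B^{\Gamma_k}$.
\item Over a number field $K$, the group $\Sha^2(K,B)$ is dual to $\Sha^1(K,\widehat B)$.
\item The map $H^i(K,B)\to\prod_{v\text{ real}}H^i(K_v,B)$ is onto for $i=1,2$ and bijective for $i=3$. For $i=1$ and $B\neq0$ its kernel is infinite.
\end{enumerate}
\end{theorem}

We also use the non-abelian Shapiro lemma \cite{Sti}. Suppose $F=\prod_{i\in I}F_i$ and $\E$ permutes the factors. Let $k_i$ be the field of definition of $i\in I$. The stabilizer of $F_i$ in $\E$, modulo the other factors, is an extension $\E_i$ of $\Gamma_{k_i}$ by $F_i$. The lemma says that conjugacy classes of sections of $\E$ correspond, by restriction, to families of conjugacy classes of sections of the $\E_i$, with one $i$ from each orbit. Over a number field, real data for $\E$ correspond in the same way to real data for the $\E_i$.

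\subsection{Extensions by solvable groups}

To every extension $\E$ of $\Gamma$ by $F$ one can attach a homogeneous space $X$ of some $\SL_n$ with geometric stabilizer $F$, and conversely \cite[\S9]{PS}. For $k=K$ or $k=K_v$, the $\SL_n(k)$-orbits on $X(k)$ are the conjugacy classes of sections over $\Gamma_k$. These orbits are open when $k=K_v$. Let $\Br_{\rm nr}(X)$ be the unramified Brauer group.

\begin{theorem}[Harpaz--Wittenberg, Demeio]\label{thm:BM}
If $F$ is solvable, then $X(K)$ is dense in the set of points of $\prod_vX(K_v)$ that are orthogonal to $\Br_{\rm nr}(X)$.
\end{theorem}

\noindent This is \cite[Theorem 1.1]{Dem}. If $F$ is a $2$-group on which $\E$ acts through a $2$-group, it is contained in \cite[Th\'eor\`eme B]{HW}. The next proposition should be compared with \cite{HLL}, where real approximation is also derived from that theorem.

\begin{prop}\label{prop:real}
Suppose that a section $s$ of $\E$ normalizes a Sylow $2$-subgroup $P$ of $F$. Then every real datum is matched by a section that normalizes $P$.
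\end{prop}

\begin{proof}
For $v$ real, $P\,s(\Gamma_v)$ is a Sylow $2$-subgroup of the preimage of $\Gamma_v$ in $\E$. So $s_v$ is $F$-conjugate to a section with values in it, and we may replace $\E$ by $P\,s(\Gamma)$ and $F$ by $P$.

Let $x\in X(K)$ correspond to $s$, and $x_v\in X(K_v)$ to $s_v$. Let $\theta,\theta'$ be the images of complex conjugation under $s,s_v$. Then $g=\theta'\theta\in P$ is inverted by $\theta$. Write $X_{K_v}=\SL_n/P$ with base point $x$. The subgroup $\langle g\rangle$ is then a real algebraic subgroup isomorphic to some $\mu_e$, and both $x$ and $x_v$ lift to real points of $\SL_n/\mu_e$. This variety is stably rational, so its unramified Brauer classes are constant. Hence $b(x_v)=b(x)$ in $\Br(K_v)$ for all $b\in\Br_{\rm nr}(X)$. The family equal to $x_v$ at the real places and to $x$ elsewhere is therefore orthogonal to $\Br_{\rm nr}(X)$, and Theorem \ref{thm:BM} applies.
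\end{proof}

The following proposition is what Lemma \ref{lem:nontoral}(b) calls for. It is the counterpart in our setting of the result of \cite{IL}. For a quadratic character $a$, we write $M\otimes a$ for the twist of a module $M$ by $a$.

\begin{prop}\label{prop:dihedral}
Let $M$ be a cyclic $\Gamma$-module of $2$-power order at least $4$, and let $\delta\in H^1(K,M/2M)$. Suppose that $\Gamma_v$ acts trivially on $M$ at each real place where $\delta_v\neq0$. Then $\delta$ lifts to $H^1(K,M\otimes a)$ for some $a:\Gamma\to\{\pm1\}$.
\end{prop}

\begin{proof}
We may assume $\delta\neq0$. We need a section of
\[
\E=\{(t,\pm1,\gamma)\in(M\rtimes\{\pm1\})\rtimes\Gamma\mid t\equiv\delta(\gamma)\bmod 2M\},
\]
which is an extension by the dihedral group $P=2M\rtimes\{\pm1\}$. By Theorem \ref{thm:BM} it suffices to show that there are local sections everywhere and that $\Br_{\rm nr}(X)$ consists of constant classes.

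Local sections exist where $\delta_v=0$. At a real place with $\delta_v\neq0$, take $a$ non-trivial. Let $k=K_v$ be non-archimedean with $\delta_v\neq0$. The obstruction to lifting $\delta_v$ lies in $H^2(k,2M\otimes a)$. By local duality, the map from this group to $H^2(k,2M/4M)=\Z/2$ is injective for all $a$ with at most one exception. The image of the obstruction is $\beta+a\cup\delta_v$, where $\beta$ does not depend on $a$. The group $H^1(k,\Z/2)$ has order at least $4$ and the cup product is non-degenerate, so the image vanishes for at least two $a$. This gives a local section.

Let $b\in\Br_{\rm nr}(X)$. Since $P$ has a cyclic subgroup of index $2$, the class $b$ vanishes over $\ol K$ \cite{Bog}. So it defines a class $z\in H^1(K,\widehat{P^{\rm ab}})$, which is zero only if $b$ is constant. The values of $b$ on two sections over $\Gamma_v$ differ by the cup product of $z_v$ with their difference in $H^1(K_v,P^{\rm ab})$, see \cite[\S4.1]{Sko}. For almost all $v$, the class $b$ is constant on $X(K_v)$.

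The elements $r_0=(0,-1)$ and $r_1=(2,-1)$ form a basis of $P^{\rm ab}=\F_2^2$, and $\Gamma$ permutes this basis through $\delta$. Let $K'$ be the quadratic field of $\delta$. Take a place $v$ that splits in $K'$, outside a finite set of bad places. Then $z_v$ is unramified and there is an unramified section. Frobenius preserves the $P$-class of $r_i$, so it has a lift that centralizes $r_i$. Hence there is also a section sending a generator of tame inertia to $r_i$. Comparing the two sections shows that $z(\mathrm{Frob}_v)$ vanishes on $r_0$ and $r_1$, so $z_v=0$. By Chebotarev's theorem $z$ vanishes over $K'$. As $\widehat{P^{\rm ab}}$ is induced from $K'$, Shapiro's lemma gives $z=0$.
\end{proof}

\section{Galois cohomology of normalizers of tori}\label{sec:tori}

\subsection{Local fields}

Let $M$ be a finite cyclic $\Gamma_k$-module, written additively, and let $\U$ be an extension of $\Gamma_k$ by $M$ with class $\alpha\in H^2(k,M)$. Let $E$ be an \'etale $k$-algebra, corresponding to a finite $\Gamma_k$-set $X$. A class in $H^1(\U,M^X)$ is said to have \emph{weight $e$} over $E$ if its restriction to $M\subset\U$ is $t\mapsto(et,\dots,et)$. The classes of weight $0$ form the group $H^1(E,M)$. Classes of weight $1$ exist exactly when $\alpha$ vanishes over $E$. The sum $M^X\to M$ induces the corestriction, which multiplies weights by $[E:k]$ and is transitive in towers. All these notions decompose along the primary parts of $M$.

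\begin{lemma}\label{lem:cores}
Let $k$ be a non-archimedean local field, and let $d\in H^1(\U,M)$ have weight $n$. Then $d$ is the corestriction of a class of weight $1$ over some \'etale algebra of degree $n$, in each of the following cases:
\begin{enumerate}[label=(\alph*)]
\item $n$ is odd or $|M|\not\equiv2\bmod4$;
\item $|M|\equiv2\bmod4$ and the $2$-part of $\alpha$ is zero;
\item $|M|\equiv2\bmod4$, $n\geq4$ is even, and the odd part of $\alpha$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $n=\ell e$ with $\ell$ prime. By induction and transitivity, it suffices to show that $d$ is the corestriction of a class of weight $e$ over an algebra of degree $\ell$. On the part of $M$ prime to $\ell$, the restriction of $d/\ell$ works for any algebra. So let $M$ be a non-trivial $\ell$-group, of order at least $4$ if $\ell=2$. Represent $d$ by a cocycle. Its reduction modulo $\ell$ vanishes on $M$ and defines $\delta\in H^1(k,M/\ell M)$.

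Let $X$ be a $\Gamma_k$-set with $\ell$ elements, and let $T_X$ be the kernel of the sum $M^X\to M$. Choose a continuous map $c:\U\to M^X$ with
\[
\textstyle\sum_i c_i=d,\qquad c_i(tu)=et+c_i(u)\quad\text{for }t\in M,\ u\in\U .
\]
Its coboundary descends to a $2$-cocycle of $\Gamma_k$ with values in $T_X$. The class $o(X)\in H^2(k,T_X)$ of this cocycle vanishes exactly when $c$ can be chosen to be a cocycle. So we need $X$ with $o(X)=0$.

If $\Gamma_k$ acts non-trivially on $\widehat M[\ell]$, then $H^2(k,M)=0$, and the set $X$ with trivial action works. So assume that this action is trivial, that is, $M/\ell M\cong\mu_\ell$. For $a\in\Hom(\Gamma_k,\Z/\ell)$, let $X_a$ be $\Z/\ell$ with $\Gamma_k$ acting by translation through $a$. The map
\[
\textstyle\pi:T_{X_a}\to M/\ell M,\qquad (t_i)\mapsto\sum_i i\,t_i
\]
is equivariant and onto. The same $c$ can be used for all $a$. Put $h=\sum i\,c_i \bmod \ell M$. Then $\pi(\partial c)(u,u')=\partial h(u,u')+a(u)\,u\cdot d(u')$, and hence
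\begin{equation}\label{eq:obstruction}
\pi_*o(X_a)=\pi_*o(X_0)+a\cup\delta .
\end{equation}

Let $\ell$ be odd. Then $\ell$ divides $\sum i$, so $h$ descends to $\Gamma_k$ and $\pi_*o(X_0)=0$. The dual of $T_{X_a}$ is $\widehat M\otimes\Z[\zeta]$, with $\zeta$ a primitive $\ell$-th root of unity. If $a\neq0$, some element of $\Gamma_k$ acts on it by $\theta\zeta$ with $\theta\equiv1\bmod\ell$. Since $\theta\zeta-1$ is a uniformizer of $\Z_\ell[\zeta]$, the invariants have order $\ell$. By local duality $\pi_*$ is then bijective.

Now choose $b\in k^\times\setminus k^{\times\ell}$ such that $\delta$ is a multiple of the class of $b$, and let $X$ be the set of $\ell$-th roots of $b$. The vanishing of $o(X)$ can be tested over $k(\mu_\ell)$, whose degree is prime to $\ell$. Over that field $X=X_a$ with $a\neq0$, and $\delta$ is a multiple of $a$. Thus $a\cup\delta=0$, and \eqref{eq:obstruction} gives $o(X)=0$.

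Let $\ell=2$. Then $T_{X_a}=M\otimes a$. By local duality $\pi_*$ is bijective for every $a$ other than the character through which $\Gamma_k$ acts on $\widehat M[4]$. If $\delta\neq0$, then \eqref{eq:obstruction} vanishes for at least two $a$, because $|H^1(k,\Z/2)|\geq4$. If $\delta=0$, then $d$ has values in $2M$ and we can choose $c$ with $c_0=c_1$. In that case $\partial c_1$ has values in $M[2]\subset2M$, so \eqref{eq:obstruction} vanishes for all $a$. This proves (a).

(b) Write $n=2^jn'$ with $n'$ odd. Apply (a) to the odd part of $d$, divided by $2^j$. This gives an algebra $E'$ of degree $n'$, and $E=(E')^{2^j}$ works for the odd part of $M$. For the $2$-part, classes of weight $1$ exist over $E$. The corestriction of such a class differs from $d$ by an element of $H^1(k,\Z/2)$. This element is a corestriction, because $E$ has a field factor of odd degree.

(c) Take two distinct quadratic fields $E_1,E_2$ and put $E=E_1\times E_2^{n/2-1}$. Then $\alpha$ vanishes over $E$. The corestriction $H^1(E,M)\to H^1(k,M)$ is onto. This is clear on the odd part, and on the $2$-part it holds because the two norm groups generate $k^\times$.
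\end{proof}

We now apply this to monomial groups. Let $M\subset\ol\F_p^\times$ be a finite subgroup containing $-1$, and let $\Mon_n$ be the group of monomial $n\times n$ matrices with entries in $M$. Put $N_n=\ker(\det:\Mon_n\to M)$ and $\ol N_n=\Mon_n/M$. Let a finite group $\Psi$ act on $M$, and entrywise on these groups. A \emph{monomial extension} is an extension $\mathcal F$ of $\Gamma_k$ by $N_n$ together with a homomorphism $r:\mathcal F\to\ol N_n\rtimes\Psi$. We require that $r$ extends the natural map on $N_n$ and induces the conjugation action on $N_n$. To such an extension we attach
\[
\U=\{(f,g)\in\mathcal F\times(\Mon_n\rtimes\Psi)\mid r(f)=gM\}\big/\{(x,x)\mid x\in N_n\}.
\]
This is an extension of $\Gamma_k$ by $\{1\}\times M$. We call its class $\alpha$ the \emph{multiplier} of $\mathcal F$. The determinant of the $\Mon_n$-component of $g$ is a cocycle $d:\U\to M$ of weight $n$.

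\begin{lemma}\label{lem:monomial}
Let $k$ be a non-archimedean local field. If $n$, $M$ and $\alpha$ satisfy one of the conditions of Lemma \ref{lem:cores}, then $\mathcal F$ has a section.
\end{lemma}

\begin{proof}
Let $\eta\in H^1(k,M)$ be the image of the Kummer class of $(-1)^{n(n-1)/2}$ under $\{\pm1\}\to M$. It is trivial if $p=2$. By Lemma \ref{lem:cores}, $d\eta$ is the corestriction of a class of weight $1$ over an algebra $E=k[x]/(f)$ of degree $n$. Let $w:\Gamma_k\to S_n$ be the action on the roots of $f$. The discriminant of $f$ is $(-1)^{n(n-1)/2}N_{E/k}(f'(x))$, so $\eta\cdot\sgn(w)$ is a corestriction of weight $0$.

Hence there is a cocycle $c:\U\to M^n$ of weight $1$ with $\sgn(w)\prod c_i=d$. Equality holds at first up to a coboundary, which we absorb into $c$. Together with $w$ and the map to $\Psi$, the cocycle $c$ defines a homomorphism $h:\U\to\Mon_n\rtimes\Psi$. It is the identity on $M$ and has determinant $d$. So each $u\in\U$ has a unique representative of the form $(f_u,h(u))$. The map $u\mapsto f_u$ is a homomorphism that is trivial on $M$, and it descends to a section of $\mathcal F$.
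\end{proof}

\subsection{Number fields}

In this subsection $S$ is toral, $\E$ is an extension of $\Gamma$ by $S$, and $(s_v)$ is a real datum. We use the notation of Section \ref{sec:groups}. By Lemma \ref{lem:involutions} we may assume that each $s_v$ acts on $S$ through $\ol N\rtimes\Psi$.

Suppose that $\widetilde\E$ is an extension of $\Gamma$ by $\bG^\Phi$ which induces the outer action given by $\Gamma\to\Out(S)$. Then $\widetilde\E/Z=\E$, because $S$ has trivial centre. Let $\cN\subset\widetilde\E$ be the preimage of $\ol N\rtimes\Psi$. It is an extension of $\Gamma$ by $N$, since $\ol G=S\ol T$.

\begin{prop}\label{prop:local}
One can choose $\widetilde\E$ such that $\cN$ has a section over every $\Gamma_v$, and such that for $v$ real there is a section $\tilde s_v$ lifting $s_v$.
\end{prop}

\begin{proof}
By \cite{EM}, the obstruction to the existence of $\widetilde\E$ lies in $H^3(K,Z)$, and the choices form a torsor under $H^2(K,Z)$. The obstruction vanishes at each real place, where $s_v$ lifts the outer action to an action. So it vanishes by Theorem \ref{thm:duality}(iii). Changing $\widetilde\E$ by a class in $H^2(K,Z)$ shifts the obstruction to lifting $s_v$ by the localization of that class. By the same theorem we can arrange that all $s_v$ lift. The lifts lie in $\cN$.

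In type $A_{n-1}$ the extension $\cN$ is monomial, with some multiplier $\alpha\in H^2(K,M)$. Lemma \ref{lem:monomial} gives sections at all finite places, unless $n$ is even and $|M|\equiv2\bmod4$. In that case $n\geq4$, and $Z$ contains the $2$-part $\{\pm1\}$ of $M$. Changing $\widetilde\E$ by a class in $H^2(K,\{\pm1\})=\Br(K)[2]$ adds that class to $\alpha$. Fix a finite place $v_1$ at which the odd part of $\alpha$ vanishes. Using a class that is trivial at the real places, we make the $2$-part of $\alpha$ vanish at all finite places other than $v_1$. Then condition (c) of Lemma \ref{lem:cores} holds at $v_1$, and condition (b) holds at the other finite places.

In types $D_n$ and $E_6$, let $J$ be the set of simple roots whose fundamental weight lies outside the root lattice. It has type $A_2^2$ in $E_6$, type $A_1^{(n-3)/2}A_3$ in case (T2), and type $A_1^{n/2+1}$ in case (T3). The subgroup $\bL$ generated by the root subgroups of $\pm J$ is a product of groups $\SL_{n_i}$, and it is stable under $\Phi$ and $\Psi$. The torus $\bT\cap\bL$ is the common kernel of the other fundamental weights, so it contains $Z(\bG)$. By Lang's theorem, the $\Phi$-fixed points of $(\bT\cap\bL)/Z(\bG)$ map onto $D=H^1(\Phi,Z(\bG))$.

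Hence the preimage of $(\bL/Z(\bG))^\Phi\rtimes\Psi$ in $\cN$ is an extension of $\Gamma$ by $N\cap\bL=\prod N_{n_i}$. The stabilizer of a factor in $\Psi$ acts on that factor entrywise. So over any $K_v$, Shapiro's lemma reduces the existence of a section to monomial extensions of degree $n_i$. Either $n_i=3$ or $4$ divides $|M|$, so condition (a) of Lemma \ref{lem:cores} holds.
\end{proof}

Fix such an extension $\cN$. We have $\cN/T=W\rtimes\Gamma$, where $\Gamma$ acts on $W$ through $\Delta$ in case (T3) and trivially otherwise. Choose a finite Galois extension $L/K$ containing the $|N|$-th roots of unity such that $\cN$, together with its map to $\Aut(S)$, is pulled back from an extension $\cN_0$ of $\Gal(L/K)$. Over $\Gamma_L$ we then have $\cN=N\times\Gamma_L$. The next lemma is an instance of the fibration method with an auxiliary place.

\begin{lemma}\label{lem:generic}
There is a section $w$ of $W\rtimes\Gamma$ such that
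\begin{enumerate}[label=(\roman*)]
\item for $v$ real, $w|_{\Gamma_v}$ is conjugate to the image of $\tilde s_v$;
\item for every $v$, the section $w|_{\Gamma_v}$ lifts to $\cN$;
\item $w$ maps $\Gamma_L$ onto $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak t=Q^\vee\otimes\ol K$, with its $K$-structure twisted by the action of $\Gamma$ through $\Delta$ in case (T3). By Chevalley's theorem, $V=\mathfrak t/W$ is an affine space over $K$ on which scalars act with positive weights. Let $f\in K[V]$ be the discriminant. For $k=K$ or $K_v$, a point $x\in V(k)$ with $f(x)\neq0$ defines a conjugacy class of sections $w_x$ of $W\rtimes\Gamma_k$, namely the stabilizers of the points of $\mathfrak t$ above $x$. By Hilbert's Theorem 90, every section arises in this way. The class $w_x$ is invariant under scaling of $x$, and over $K_v$ it is locally constant in $x$.

Let $Y\subset\{f=0\}$ be the image of the points lying on at least two root hyperplanes. It has codimension $2$ in $V$. Above its complement, the stabilizers in $W$ are trivial or generated by a reflection. Fix $y\in V(K)$ at which the homogeneous part of $f$ of highest ordinary degree does not vanish. Projection along $y$ is finite on $Y$, so the lines with direction $y$ that miss $Y$ form a dense open set.

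\emph{Choice of the point.} Let $\Sigma$ be a finite set of places containing the infinite places, those dividing $|N|$, and those ramified in $L$. Take it so large that outside $\Sigma$ all the above data are integral, the map $\mathfrak t\to V$ is finite, the statement on stabilizers holds over the residue field, the highest part of $f$ is a unit at $y$, and the residue field has more than $\deg f$ elements. For $v\in\Sigma$ fix a local section of $\cN$, equal to $\tilde s_v$ if $v$ is real. For each $g\in W$, add to $\Sigma$ a new place that splits completely in $L$, with an unramified section sending Frobenius to a lift of $g$.

By weak approximation there is $x\in V(K)$ such that $w_x$ is the image of the chosen section for all $v\in\Sigma$, and such that the line $\{x+ty\}$ misses $Y$. Both properties survive scaling of $x$ by all but finitely many integers, so we may assume that $x$ is integral outside $\Sigma$. Let $\Sigma'$ be the finite set of places outside $\Sigma$ at which the reduction of the line meets that of $Y$. For $v\in\Sigma'$, choose an integral $t_v\in K_v$ for which $f(x+t_vy)$ is a unit.

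By Puiseux's theorem, the point $x+ty$ lifts to $\mathfrak t$ over $L'((t^{-1/e}))$ for some $e$ and some number field $L'\supset L(\mu_e)$. These series are algebraic, so they converge at each place for $t$ large. Choose $v_0\notin\Sigma\cup\Sigma'$ splitting completely in $L'$. By strong approximation there are infinitely many $t\in K$ that are close to $0$ at $\Sigma$, close to $t_v$ at $\Sigma'$, and integral at all other places except $v_0$. Since $K$ is discrete in the adeles, they are unbounded at $v_0$. Take one that is large at $v_0$, and put $w=w_{x+ty}$.

\emph{Verification.} Property (i) is clear. The group $w(\Gamma_L)$ meets every conjugacy class of $W$, which gives (iii). Property (ii) holds at $\Sigma$ by construction.

At $v_0$, the section $w$ is a homomorphism $\Gamma_{v_0}\to W$ that factors through the cyclic Galois group of $K_{v_0}(t^{1/e})$. The group $\Gamma_{v_0}^{\rm ab}/|N|$ is free over $\Z/|N|$, because $v_0\nmid|N|$ and $K_{v_0}$ contains the $|N|$-th roots of unity. So this homomorphism lifts to a cyclic subgroup of $N$.

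At any other place $v$, the point $x+ty$ is integral and its reduction lies outside $Y$. The image of inertia under $w$ fixes the reduction of a point above it. So this image is trivial or generated by a reflection $s_\alpha$. In the first case we simply lift Frobenius to $\cN_0$. In the second case $w$ factors through the tame quotient, which has generators $\sigma,\tau$ and the relation $\sigma\tau\sigma^{-1}=\tau^{q_v}$, where the order $q_v$ of the residue field is odd. Send $\tau$ to some $u\in C_\alpha$. Any lift $\dot\sigma\in\cN_0$ of the image of $\sigma$ centralizes $s_\alpha$, and hence preserves $C_\alpha$. We also have $u^{q_v}\in C_\alpha$. By \eqref{eq:transitive} we can multiply $\dot\sigma$ by an element of $T$ so that $\dot\sigma u\dot\sigma^{-1}=u^{q_v}$. This defines the required lift.
\end{proof}

\begin{prop}\label{prop:toral}
The real datum $(s_v)$ is matched by a section of $\E$ that normalizes $T/Z$.
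\end{prop}

\begin{proof}
The section $w$ of Lemma \ref{lem:generic} makes $T$ a $\Gamma$-module. By (ii), the obstruction to lifting $w$ to $\cN$ lies in $\Sha^2(K,T)$. We show that the dual group $\Sha^1(K,\widehat T)$ is zero, where $\widehat T=\Lambda\otimes\widehat M$.

The group $\Gamma_L$ acts on $\widehat T$ through its surjection onto $W$. Let $z\in\Sha^1(K,\widehat T)$. By Chebotarev's theorem, $z|_{\Gamma_L}$ is inflated from a cocycle $z'$ of $W$ that is trivial on every cyclic subgroup. Let $s_i$, $\alpha_i$, $\omega_i$ be the simple reflections, simple roots and fundamental weights. Then
\[
z'(s_i)\in(1-s_i)\widehat T=\alpha_i\otimes\widehat M,
\]
say $z'(s_i)=\alpha_i\otimes m_i$. The element $\xi=\sum\omega_i\otimes m_i$ satisfies $(1-s_i)\xi=z'(s_i)$ for all $i$. So $z'$ is a coboundary and $z|_{\Gamma_L}=0$. Each $\alpha_i$ is primitive in $\Lambda$, so the same formula shows that $\widehat T^W=0$. The inflation-restriction sequence now gives $z=0$.

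Thus $w$ lifts to a section $s$ of $\cN$. By (i), after conjugating $\tilde s_v$ by an element of $N$, the sections $\tilde s_v$ and $s|_{\Gamma_v}$ differ by a cocycle with values in $T$. By Theorem \ref{thm:duality}(iii) we can change $s$ by a class in $H^1(K,T)$ so that it matches $(\tilde s_v)$. Its image in $\E$ is the required section.
\end{proof}

\section{Galois cohomology of finite groups}\label{sec:finite}

We now combine the preceding results.

\begin{theorem}\label{thm:simple}
Let $\E$ be an extension of $\Gamma$ by a non-empty product $F$ of non-abelian simple groups. Every real datum is matched by a section that normalizes a non-trivial abelian subgroup of $F$.
\end{theorem}

\begin{proof}
The group $\E$ permutes the simple factors. Suppose that a section of $\E_i$ normalizes an abelian subgroup of the $i$-th factor. Then a section of $\E$ inducing it normalizes the product of the translates of that subgroup. By Shapiro's lemma we may therefore assume that $F=S$ is simple. The sections of $\E$ are then the lifts to $\Aut(S)$ of the outer action $\rho:\Gamma\to\Out(S)$.

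If $S$ is toral, apply Proposition \ref{prop:toral}. Otherwise it suffices to find one lift that normalizes a Sylow $2$-subgroup $P$ of $S$. Indeed, Proposition \ref{prop:real} then gives a matching section that normalizes the centre of $P$.

In case (a) of Lemma \ref{lem:nontoral}, the complement provides such a lift. In case (b), write $\rho=(\delta,\psi)$ and let $\Gamma$ act on $M$ through $\psi$. The existence of $s_v$ shows that $\psi$ is trivial at each real place where $\delta$ is not. By Proposition \ref{prop:dihedral}, $\rho$ lifts to $(M\rtimes\{\pm1\})\rtimes\Psi$, and we compose with $j$.

Finally, let $S$ be the Tits group, so that $|\Out(S)|=2$. By \cite{ATLAS} there is no involution in $\Aut(S)\setminus S$, so $\rho$ is trivial at the real places. Moreover $\Aut(S)$ has a subgroup $H.2\subset\Aut(H)$ that meets $S$ in $H=\PSL_2(25)$. Regard $\rho$ as a map to $H.2/H\subset\Out(H)$. The group $H$ falls under case (b), with $|\Psi|=2$. So $\rho$ lifts to a $2$-subgroup of $H.2$, and this subgroup normalizes a Sylow $2$-subgroup of $S$.
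\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
We use induction on $|F|$. Let $F_1\subset F$ be a minimal non-trivial normal subgroup of $\E$. It is a product of non-abelian simple groups. By induction, $\E/F_1$ has a section $\ol s$ matching the image of the real datum. After conjugation, each $s_v$ lifts $\ol s|_{\Gamma_v}$. The preimage of $\ol s(\Gamma)$ in $\E$ is then an extension by $F_1$ with real datum $(s_v)$, and Theorem \ref{thm:simple} applies to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:number}]
Let $F_1$ be a minimal non-trivial normal $\Gamma$-stable subgroup of $F(\ol K)$. It is abelian or a product of non-abelian simple groups. In the first case let $c$ be the trivial cocycle. In the second case, apply Theorem \ref{thm:simple} to $F_1\rtimes\Gamma$ and the real datum given by the canonical section. Either way we obtain a cocycle $c$, trivial at the real places, such that the twist ${}_cF$ has an abelian $K$-subgroup $B\neq1$.

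The map $H^1(K,B)\to H^1(K,{}_cF)\cong H^1(K,F)$ has fibres of size at most $|F|$, see \cite[I.5.3--5.4]{Ser}. By Theorem \ref{thm:duality}(iii), infinitely many classes of $H^1(K,B)$ are trivial at the real places. Their images agree with $c$ at these places, so they are trivial there too.
\end{proof}

\begin{remark}
The preprint \cite{Dem} enters these proofs only through Proposition \ref{prop:real}, for non-toral groups of Lie type in characteristic $2$. Elsewhere \cite{HW} suffices. In particular \cite{Dem} is not needed for the infinitude of $H^1(K,F)$, nor for Theorem \ref{thm:existence} over totally imaginary fields.
\end{remark}

\begin{remark}
For a non-trivial abelian group scheme, the number of torsors of height at most $x$ grows at least like a positive power of $x$. Heights are compatible with twisting and with passage to subgroups, see \cite{DY} for both facts. The proof above therefore gives such a lower bound for every finite group scheme $F\neq1$.
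\end{remark}

Combining Theorem \ref{thm:existence} with Demeio's theorem gives the following result. It covers in particular all almost simple stabilizers.

\begin{corollary}
Let $X$ be a homogeneous space of $\SL_n$ over $K$ with finite geometric stabilizer $F$. Suppose that the last term $F_1$ of the derived series of $F$ has no abelian composition factor. Then the Brauer--Manin obstruction is the only obstruction to the Hasse principle on $X$.
\end{corollary}

\begin{proof}
Let $\E$ be the extension attached to $X$, and let $X'$ be a homogeneous space of some $\SL_{n'}$ attached to $\E/F_1$. The quotient of $\SL_n\times\SL_{n'}$ by the diagonal semilinear action of $\E$ maps to $X'$ and is an $\SL_{n'}$-torsor over $X$. Such a torsor is Zariski-locally trivial. So a family of local points of $X$ orthogonal to $\Br_{\rm nr}(X)$ gives a family on $X'$ orthogonal to $\Br_{\rm nr}(X')$. By Theorem \ref{thm:BM}, $\E/F_1$ has a section matching the image of the resulting real datum. Theorem \ref{thm:existence} lifts this section to $\E$.
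\end{proof}

\section{Applications for real and rational forms}\label{sec:applications}

For a rational Lie algebra $\g$ with automorphism group $G$, the rational forms of $\g\otimes\C$ are classified by $H^1(\Q,G)$. Those of $\g\otimes\R$ are the classes that become trivial over $\R$, see \cite[\S3.1]{DW}.

\begin{proof}[Proof of Theorem \ref{thm:lie}]
(i) Let $F\subset G$ be the given subgroup. It embeds in the finite group $G/G^0$, so the composite
\[
H^1(\Q,F)\to H^1(\Q,G)\to H^1(\Q,G/G^0)
\]
has finite fibres. The first map then has finite fibres as well, and Theorem \ref{thm:number} gives the claim.

(ii) Here $G^0$ is unipotent, so the Levi decomposition reads $G=G^0\rtimes F$ with $F$ a finite $\Q$-subgroup. If $F=1$, then $H^1(\Q,G)$ is trivial. Otherwise (i) applies.

(iii) The condition is clearly necessary, so assume that it holds. The orbit of the structure constants of $\n$ under complex base change is then a variety defined over $\Q$. Its real algebraic points are dense in its real points, and the orbits of real base change are open. So we may assume that the structure constants of $\n$ are real algebraic numbers. They define a Lie algebra $\mathfrak m$ over $\ol\Q$ that is isomorphic to all its Galois conjugates.

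Let $\mathcal A$ be the group of semilinear automorphisms of $\mathfrak m$. It maps onto $\Gamma=\Gal(\ol\Q/\Q)$, and its continuous sections give the rational forms of $\mathfrak m$. The real form $\n$ gives a section over the real place. Let $U$ be the identity component of $\Aut(\mathfrak m)$. By Theorem \ref{thm:existence}, $\mathcal A/U$ has a section matching the one given by $\n$. The unipotent group $U$ has a characteristic filtration whose quotients are vector groups, and these have vanishing $H^1$ and $H^2$. So sections of $\mathcal A/U$ lift to $\mathcal A$, uniquely up to conjugation by $U$, both globally and at the real place. The global lift defines a rational form of $\n$.
\end{proof}

Part (i) includes the situation of \cite{DW}, where $F$ is the automorphism group of the quotient graph. For parts (i) and (ii) one cannot get by with a special class of finite groups. By Bryant and Groves \cite{BG}, every linear algebraic group over $\Q$ is the group induced on the abelianization by the automorphisms of some nilpotent Lie algebra. In particular, every finite group scheme is the component group for some characteristically nilpotent Lie algebra.

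Our methods do not decide the following question.

\begin{question}
Is $H^1(K,G)$ infinite for every disconnected linear algebraic group $G$ over a number field $K$?
\end{question}

\noindent A positive answer would contain a statement of inverse Galois type. Suppose that a Galois extension $L/K$ with group $H\neq1$ is a maximal subfield of a central division algebra $A$ over $K$. Let $G$ be the algebraic subgroup of $\GL_1(A)$ consisting of the elements that normalize $L$ and act on it, over $\ol K$, by automorphisms of $H$-Galois algebras. Then $G$ is disconnected, and $H^1(K,G)$ classifies the $H$-Galois algebras that embed in $A$. All of these are fields. So the infinitude of $H^1(K,G)$ would turn one realization of $H$ over $K$ into infinitely many, and we know no way to do this for a general simple group $H$.

\end{document}
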